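\documentclass[11pt,letterpaper]{article}
\usepackage{mathpazo,amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\Lab}{\operatorname{Lab}}
\newcommand{\head}{\operatorname{head}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}

\title{Quasi-Polylogarithmic Approximation for\\ Single-Source Directed $k$-Edge-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-connected directed Steiner tree problem ($k$-DST) asks for a cheapest subgraph of a given digraph in which a root has $k$ arc-disjoint paths to each vertex of a terminal set $T$. Polylogarithmic approximations in quasi-polynomial time are known for $k=1$ [Charikar et al., SODA'98] and $k=2$ [Grandoni and Laekhanukit, STOC'17]. On general digraphs the trivial ratio $|T|$ has not been beaten for any $k\ge3$, and hardness exponential in $k$ has been claimed [Liao, Chen, Laekhanukit and Zhang, ICALP'22].

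We give randomized algorithms for every $k$ and every digraph, with no restriction on depth. For graphs of size $n$ we obtain the following.
\begin{itemize}
\item A $(k\log n)^{O(\log\log n)}$-approximation in time $n^{O(\log n)}$. The ratio is $2^{O((\log\log n)^2)}$ for polylogarithmic $k$, and it is $n^{o(1)}$ whenever $k=n^{o(1/\log\log n)}$.
\item An $n^{\epsilon}(k\log n)^{O(\log\log n)}$-approximation in polynomial time, for every fixed $\epsilon>0$.
\end{itemize}
Factors polynomial in $k$ and in $\log n$ are known to be unavoidable, so the first ratio matches the known lower bounds up to the $\log\log n$ in the exponent. It also shows that label cover does not reduce to $k$-DST with logarithmic $k$, unless $\mathsf{NP}$ has randomized quasi-polynomial-time algorithms. The results extend to vertex-connectivity, non-uniform requirements and directed subset $k$-connectivity.
\end{abstract}

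\section{Introduction}

A network that distributes data from one source should keep working when a few of its links fail. When links are one-way, the basic model for designing such a network is the \emph{$k$-connected directed Steiner tree} problem ($k$-DST). The input is a digraph $G=(V,E)$ with nonnegative arc costs, a root $r$, terminals $T\subseteq V\setminus\{r\}$ and an integer $k$. We must buy a cheapest set of arcs that contains $k$ arc-disjoint $(r,t)$-paths for each $t\in T$. Throughout, $n=|V|+|E|$.

The case $k=1$ is the directed Steiner tree problem (DST). Its algorithms rest on the fact that an optimal solution is a tree, whose height can be reduced at small cost \cite{Zel,HRZ,CCC}. For $k=2$, Grandoni and Laekhanukit \cite{GL} decompose a solution into two trees. No such decomposition is available for $k\ge3$, and on general digraphs the best guarantee has been the ratio $|T|$ obtained by treating each terminal separately. Liao, Chen, Laekhanukit and Zhang \cite{LCLZ} showed that this ratio is nearly optimal when $k$ is much larger than $|T|$. They list an upper bound in terms of $k$ as unknown for all $k\geq3$.

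We prove such a bound.

\begin{theorem}\label{thm:main}
For every integer $1\le h\le\log n$, there is a randomized $n^{O(h)}$-time algorithm for $k$-DST that, with high probability, achieves the approximation ratio $n^{O(1/h)}\,(k\log n)^{O(\log\log n)}$. Here $k$ is part of the input and the hidden constants are absolute.
\end{theorem}

Taking $h=\lfloor\log n\rfloor$ or $h=O(1/\epsilon)$ gives the last two rows of Table~\ref{tab}. The problem is hard to approximate within $\Omega(k/\log k)$ \cite{Man} and within $\log^{2-\epsilon}n$ \cite{HK}, so a ratio of the form $(k\log n)^{O(1)}$ is the most one could hope for. We do not determine whether the exponent $\log\log n$ is needed. In particular, our ratio is slightly larger than polylogarithmic even for fixed $k$.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l|l}
Instances & Ratio & Time & Source\\\hline
$k=1$ & $O(\log^2|T|/\log\log|T|)$ & quasi-polynomial & \cite{GLL}\\
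$k=2$ & $\polylog n$ & quasi-polynomial & \cite{GL}\\
$D$ layers & $O(k^{D-1}D\log n)$ & $n^{O(D)}$ & \cite{Lae}\\
quasi-bipartite & $O(\log k\log|T|)$ & polynomial & \cite{CLWZ}\\
all & $|T|$ & polynomial & trivial\\\hline
all & $(k\log n)^{O(\log\log n)}$ & $n^{O(\log n)}$ & this paper\\
all & $n^\epsilon(k\log n)^{O(\log\log n)}$ & $n^{O(1/\epsilon)}$ & this paper
\end{tabular}
\caption{Approximation algorithms for $k$-DST.}\label{tab}
\end{table}

Theorem~\ref{thm:main} also limits what hardness reductions can achieve. Minimum label cover is hard to approximate within $2^{\log^{1-\epsilon}n}$ under quasi-polynomial-time reductions \cite{Kor}. This gives the following.

\begin{corollary}\label{cor:lc}
Unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(n^{\polylog n})$, there is no polynomial-time approximation-preserving reduction from minimum label cover to $k$-DST with $k\le\polylog n$.
\end{corollary}

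Section~5 of the arXiv version of \cite{LCLZ} claims such a reduction, and derives from it the hardness factors $\Omega(2^{k/2}/k)$ and $(k/D)^{\Omega(D)}$. In the notation of that section, the path $r\to q_1^{j_1}\to q_0^1\to q_0^{1'}\to t_{ij}$ is free and shares no arc with the padding paths, so the constructed instance has optimum zero. Corollary~\ref{cor:lc} shows that the reduction cannot be repaired. Indeed, our ratio is below $2^{k/2}/k$ once $k$ exceeds a constant times $(\log\log n)^2$. The results of \cite{LCLZ} in terms of $|T|$ are not affected.

Standard reductions carry our algorithm over to related problems. In \emph{directed subset $k$-connectivity}, there is no root, and $k$ disjoint paths are required from each terminal to each other terminal.

\begin{corollary}\label{cor:var}
Theorem~\ref{thm:main} also holds for non-uniform requirements $k_t\le k$ and for directed subset $k$-connectivity. In all cases the paths may be required to be internally vertex-disjoint.
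\end{corollary}

\paragraph*{Related work.}
Without Steiner vertices, $k$-DST is solvable in polynomial time \cite{FT}. With Steiner vertices and large $k$, it is at least as hard as label cover \cite{CLNV}. Besides the cases in Table~\ref{tab}, a ratio $O(k|V\setminus T|\log|T|)$ is known when terminals have no outgoing arcs \cite{CKN}. Recent work shows that even DST has no polynomial-time $2^{\log^{1-\epsilon}n}$-approximation under a weak form of the exponential time hypothesis; see \cite{HY,BN} and the concurrent papers discussed in \cite{BN}. Thus our first ratio should not be expected in polynomial time.

Undirected graphs are better understood. Edge-connectivity has a $2$-approximation \cite{Jain}, rooted vertex-connectivity has an $O(k\log k)$-approximation \cite{Nut}, and group edge-connectivity has a ratio polynomial in $k$ and $\log n$ \cite{CLLZ}.

We borrow several tools. Height reduction is due to Zelikovsky and his coauthors \cite{Zel,HRZ}. Solving group Steiner tree \cite{GKR} on a tree of short vertex sequences is a standard continuation \cite{CEGS,Lae,GL}. Extremal minimum cuts are also used in fault-tolerant reachability \cite{BCR}. Our labels adapt random-order records \cite{Coh} and $2$-hop labels \cite{CHKZ}. Section~\ref{sec:all} uses the ellipsoid method and gradient descent with an approximate oracle, in the manner of \cite{CV,KKL}. The new ingredient is the structure theory of Sections~\ref{sec:labels}--\ref{sec:forest}.

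\paragraph*{Organization.}
Section~\ref{sec:prelim} sets up the augmentation problem and proves two lemmas on minimum cuts. Section~\ref{sec:overview} outlines the algorithm. Sections~\ref{sec:labels} and~\ref{sec:conflicts} analyze the obstacles to merging paths, and Section~\ref{sec:forest} merges paths into a forest. Section~\ref{sec:list} gives the algorithm for a polynomial number of failure scenarios. Section~\ref{sec:all} removes this restriction and completes the proofs.

\section{Preliminaries}\label{sec:prelim}

Parallel arcs are allowed. Paths are simple, while walks need not be; a vertex or arc of a walk means one occurrence of it. We write $\Lambda[x,y]$ for the part of a path $\Lambda$ from $x$ to $y$ inclusive, where $x,y$ are vertices or arcs. Logarithms are binary, and running times omit a polynomial in the encoding length of the costs. ``With high probability'' means with failure probability $n^{-c}$, for a constant $c$ as large as we need.

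We assume that the instance is feasible, that $\OPT>0$, that $n$ is large and that $(k\log n)^{\log\log n}\le n$. In the remaining feasible cases the trivial $|T|$-approximation suffices. We also assume that we know a number $\kappa$ with $\OPT\le\kappa\le2\,\OPT$. The trivial algorithm leaves $O(\log n)$ candidates for $\kappa$; we run each within the time bound and keep the cheapest feasible output.

\paragraph*{Augmentation and Demands.}
We raise the connectivity one unit at a time. The first unit is DST, which has an $O(h^3|T|^{1/h})$-approximation in time $n^{O(h)}$ \cite{CCC,HRZ}. So fix $1\le\ell<k$ and a set $H\subseteq E$ containing $\ell$ arc-disjoint $(r,t)$-paths for every $t\in T$. From now on the arcs of $H$ cost nothing.

A \emph{demand} is a pair $d=(C_d,t_d)$, where $t_d\in T$, $C_d\subseteq H$, $|C_d|=\ell$, and $H\setminus C_d$ has no $(r,t_d)$-path. There are at most $n^k$ demands. Let $B\subseteq E\setminus H$ be the set of arcs bought so far in the current augmentation. The \emph{shadow} $S_d$ is the set of vertices that $r$ cannot reach in $(H\cup B)\setminus C_d$. We say that $B$ \emph{serves} $d$ if $t_d\notin S_d$. By Menger's theorem, the connectivity has reached $\ell+1$ once all demands are served.

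\paragraph*{Minimum Cuts.}
For $X\subseteq V\setminus\{r\}$, let $\partial X$ be the set of arcs of $H$ entering $X$, and let
\[
\rho(X)=\min\{|\partial Y| : X\subseteq Y\subseteq V\setminus\{r\}\}.
\]
A set $Y$ attaining the minimum is an \emph{$X$-cut}. Unions and intersections of $X$-cuts are $X$-cuts, so there are a smallest one, $\cl(X)$, and a largest one, $\spn(X)$. A set $S$ is \emph{closed} if $S=\cl(S)$. Every $X$-cut is closed. If $d$ is unserved, then $\partial S_d=C_d$ and $S_d$ is closed.

\begin{lemma}[Folklore]\label{lem:cuts}
Let $Y$ be an $X$-cut.
\begin{enumerate}
\item[(a)] If $S\supseteq X$ is closed, then $S\cap Y$ is an $X$-cut, $S\cup Y$ is an $S$-cut, and no arc of $H$ joins $S\setminus Y$ and $Y\setminus S$ in either direction. In particular, $\cl(X)\subseteq S$.
\item[(b)] If $X\subseteq X'$, then $\rho(X')=\rho(X)$ if and only if $X'\subseteq\spn(X)$.
\item[(c)] Any $\rho(X)$ arc-disjoint paths in $H$ from $r$ to $\cl(X)$ use all arcs of $\partial Y$. Each of them enters $Y$ once and never leaves it.
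\end{enumerate}
\end{lemma}

Part (a) holds because $|\partial S|+|\partial Y|-|\partial(S\cap Y)|-|\partial(S\cup Y)|$ counts the arcs between $S\setminus Y$ and $Y\setminus S$, and is at most zero. Parts (b) and (c) are immediate.

\paragraph*{Lanes.}
Number the arcs of $H$ and give the $i$-th arc weight $2^i$. Among the unions of $\rho(X)$ arc-disjoint paths in $H$ from $r$ to $\cl(X)$, let $f_X$ be the unique one of least weight. It is acyclic, and none of its arcs has its tail in $\cl(X)$. At each vertex outside $\cl(X)\cup\{r\}$, pair the entering and leaving arcs of $f_X$ in numerical order. This splits $f_X$ into $\rho(X)$ paths, the \emph{lanes} of $X$.

The lanes of a demand $d$ are the lanes of $S_d$ for $B=\emptyset$. They remain the lanes of $S_d$ as long as $d$ is unserved, because a path in $H$ from $r$ first enters $S_d$ exactly when it first uses an arc of $C_d$.

\begin{lemma}\label{lem:lanes}
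Let $S\supseteq X$ be closed, let $M=\spn(X)$, and let $e\in\partial S$ have its head in $M$. Then $e$ lies on a lane of $X$. The part of this lane from the arc entering $M$ up to $e$ is a final part of a lane of $S$.
\end{lemma}
\begin{proof}
The arc $e$ enters the $X$-cut $S\cap M$, so it lies on a lane of $X$. Let $U=M\setminus S$. By Lemma~\ref{lem:cuts}(a),(c), both $f_X$ and $f_S$ use all arcs of $H$ from $V\setminus(S\cup M)$ to $U$ and all arcs of $H$ from $U$ to $S\cap M$. Neither uses any other arc with exactly one end in $U$. Exchanging their arcs inside $U$ therefore gives two flows of the same values. By minimality, $f_X$ and $f_S$ agree inside $U$, and so do their pairings at vertices of $U$. All inner vertices of the part in question lie in $U$.
\end{proof}

Our last preparation is a Helly-type property of shadows.

\begin{lemma}\label{lem:core}
Let $I$ be a set of unserved demands and $m\ge1$ an integer. Let the \emph{core} be the set of vertices that lie outside $S_j$ for at most $m$ demands $j\in I$. Then the core is contained in $S_j$ for all but at most $4\ell m$ demands $j\in I$.
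\end{lemma}
\begin{proof}
For each exceptional $j$, pick a core vertex $x_j\notin S_j$, and join $j$ to every other exceptional $j'$ with $x_j\notin S_{j'}$. The resulting graph has average degree at most $2m-2$. If it has more than $4\ell m$ vertices, it has an independent set $J$ of size $2\ell+1$. For $i,j\in J$ we then have $x_i\in S_j$ if and only if $i\ne j$.

For the rest of this proof, take cuts and lanes in $H\cup B$. Each $S_j$ is closed there too, with $\ell$ entering arcs. Any $\ell+1$ of the vertices $x_j$ lie in a common shadow, so $\rho$ is at most $\ell$ on them. Start from $X=\emptyset$ and add vertices $x_j$ as long as one of them increases $\rho(X)$. We end with $|X|\le\rho(X)\le\ell$, and all $x_j$ lie in $M=\spn(X)$.

Let $J'=\{j\in J:x_j\notin X\}$, so that $|J'|>\ell$. For $j\in J'$, the set $Y_j=S_j\cap M$ is an $X$-cut. Take an $(r,x_j)$-path in $H\cup B$ that avoids $S_j$. It enters $M$, so it uses an arc of a lane of $X$. Let $y_j$ be the head of the last such arc. Then $y_j\notin Y_j$. For every other $i\in J'$ we have $y_j\in Y_i$, because $x_j\in Y_i$ and only lane arcs enter $Y_i$. Two of these vertices lie on one lane, say $y_j$ no later than $y_i$. This lane leaves $Y_i$, contradicting Lemma~\ref{lem:cuts}(c).
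\end{proof}

\section{Overview of the Algorithm}\label{sec:overview}

Each demand needs only one path. If these paths could be merged into a tree, the methods for DST would apply. It is enough to merge them into a forest in which each arc of $G$ appears a small number of times.

\paragraph*{Conflicts.}
When two paths meet at a vertex $v$, we would like to keep only one of their prefixes. But the prefix of one demand may use a failed arc of the other, or start inside its shadow. A \emph{conflict} is a set of demands whose prefixes are useless to each other. Conflicts can be large even for $\ell=1$. Suppose $H$ is a path $e_1,\dots,e_N$ from $r$ to $v$, and demand $i$ loses $e_i$. The walks that start with a parallel copy of $e_i$ and then follow $H$ form a conflict of size $N$.

\paragraph*{Checkpoints.}
We show that large conflicts make paths predictable. From $H$ and the demands alone, we compute a short list of \emph{checkpoints} for each demand. Reaching a new checkpoint counts as progress, and we cut each path at its first checkpoint. After this, large conflicts are rare. Random sampling then merges almost all the paths into a forest.

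\paragraph*{The Exponent $\log\log n$.}
Every large conflict has a \emph{label} that many of its demands can compute, and that names a vertex on many of its walks. Suppose the conflicts are located at $M$ vertices. If a label occurs at few of them, we keep the demands that know it. If it occurs at many, then there are few such labels, and we move the conflicts to the vertices they name. In both cases $M$ drops to about $\sqrt M$, while conflicts shrink by a factor polynomial in $k\log n$. After $\log\log n$ rounds, so few locations remain that the relevant labels can be found by counting.

\paragraph*{Parameters.}
Until Section~\ref{sec:all}, we fix a set $\cD$ of $N\le n^{O(1)}$ demands and consider only these. For a sufficiently large constant $c_0$, let
\begin{gather*}
R=\lceil c_0\log n\rceil,\qquad L=\lceil\log N\rceil+1,\qquad s=\lceil\log\log n\rceil,\qquad \eps=R^{-3},\\
K=k^2R^2,\qquad K'=Lk^4R^2,\qquad \Gamma=32kKK',\qquad \beta=\Gamma^{s+1}R,\\
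\mu=3000L\beta^2R,\qquad P=2\mu K',\qquad \delta=\frac{\eps}{128L\beta P^3(K+1)^s}.
\end{gather*}
The numbers $\beta,\mu,P$ and $1/\delta$ are $(k\log n)^{O(\log\log n)}$, and hence polynomial in $n$. The set $B$ is arbitrary but fixed in Sections~\ref{sec:labels}--\ref{sec:forest}.

\section{Labels}\label{sec:labels}

\paragraph*{Walks.}
Let $d$ be unserved, and let $W$ be a walk ending in $S_d$. The \emph{$d$-entry} of $W$ is its last arc entering $S_d$, if there is one. The \emph{$d$-suffix} is the part of $W$ that begins with this arc. We call $W$ \emph{good} for $d$ if the $d$-entry exists and is not in $H$, and \emph{blocked} for $d$ if it exists and is in $H$. The $d$-suffix of a good walk avoids $C_d$. Buying it removes its last vertex from $S_d$.

A path $Q$ is \emph{taut} if there is a set $C\subseteq H$ of at most $\ell$ arcs with the following property: whenever $x$ precedes $y$ on $Q$ and $H\setminus C$ has an $(x,y)$-path, $Q[x,y]$ lies in $H$. Subpaths of taut paths are taut. A walk is \emph{tame} if it is a concatenation of at most $L$ taut paths, its \emph{pieces}.

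\paragraph*{Labels of a Demand.}
Order the arcs of $H$ uniformly at random. An arc of a path is a \emph{left record} if it is smaller than all earlier arcs of the path, and a \emph{right record} if it is smaller than all later ones. The number of records of either kind is a sum of independent Bernoulli variables with total mean at most $1+\ln n$. So, with high probability, every subpath of every lane of a demand has at most $R$ records of each kind. Fix such an order.

Let $\Lambda$ be a lane of $d$, and let $a,a'$ be right records of $\Lambda$, with $a$ no later than $a'$. Let $Z$ be the set of heads of the arcs of $\Lambda[a,a']$. If $\rho(Z)\le\ell$, then every pair $(a,g)$ with $g\in\partial\cl(Z)$ is a \emph{label} of $d$. The set $\Lab(d)$ of these labels has size at most $K$. It can be computed in polynomial time and does not depend on $B$.

\paragraph*{Labels of a Walk.}
A walk may be blocked at many different arcs by different demands. The next lemma accounts for all of them with few labels.

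\begin{lemma}\label{lem:label}
Every tame walk $W$ has a set $\Lab(W)$ of at most $K'$ labels with the following property. If $W$ is blocked for $j$, with $j$-entry $e$, then there are a label $(a,g)\in\Lab(W)\cap\Lab(j)$ and an occurrence of $g$ on $W$ such that:
\begin{enumerate}
\item[(a)] If $W$ is good for $i$ and its $i$-entry precedes $e$, then its $i$-entry precedes $g$, and $\head(a)\in S_i$.
\item[(b)] A closed set that contains $\head(a)$ and all vertices of $W$ after $e$ contains all vertices of $W$ after $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $W=(v_0,e_1,v_1,\dots,e_m,v_m)$ and $X_p=\{v_p,\dots,v_m\}$. Call a position $p$ \emph{critical} if $W$ is blocked for some demand whose entry is $e_p$; such a demand is a \emph{witness} for $p$. Critical positions satisfy $\rho(X_p)\le\ell$.

\emph{Tracks.} Group the critical positions by the piece containing $e_p$ and by the value $\rho(X_p)$. Consider one group, with last position $p^*$, and let $X=X_{p^*}$ and $M=\spn(X)$. For every $p$ in the group, $X\subseteq X_p\subseteq M$. If $j$ is a witness for $p$, then $Y_p=S_j\cap M$ is an $X$-cut that contains $X_p$ and is entered by $e_p$. So $e_p$ lies on a lane of $X$. Subdivide the group according to this lane, and consider the positions on one lane $\Lambda$.

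If $p<p'$ are two of them, then the tail of $e_{p'}$ lies in $Y_p$, so $e_{p'}$ comes after $e_p$ on $\Lambda$. Split the positions between consecutive $p<p'$ whenever $W$ has an arc outside $H$ between $e_p$ and $e_{p'}$. Let $C$ certify that the piece is taut. At each split, $\Lambda$ has an arc of $C$ strictly between $e_p$ and $e_{p'}$. Hence there are at most $\ell$ splits. Call the resulting sets of positions \emph{tracks}. There are at most $Lk^3$ tracks in all, and $W$ uses only arcs of $H$ between two positions of a track.

\emph{Choice of the label.} Let $e=e_p$ be the $j$-entry. Let $p_0$ be the first position of its track, with $X$, $M$ and $\Lambda$ as above. By Lemma~\ref{lem:lanes}, $\Lambda[e_{p_0},e]$ is a final part of a lane of $j$. We make four choices.
\begin{enumerate}
\item Let $a$ be the smallest arc of $\Lambda[e_{p_0},e]$, and let $Y=\cl(X\cup\{\head(a)\})$. This is an $X$-cut, so it contains all vertices of $\Lambda$ after $a$, including $v_p$. Also $Y\subseteq Y_{p_0}$, so $v_{p_0-1}\notin Y$.
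\item Let $q\in[p_0,p]$ be the last position at which $W$ enters $Y$. Then $v_q,\dots,v_p\in Y$. Let $p_1$ be the first position of the track such that $p_1\ge q$ and $e_{p_1}$ is no earlier than $a$ on $\Lambda$. Note that $p_1\le p$.
\item Let $a'$ be the smallest arc of $\Lambda[e_{p_1},e]$, and let $Z$ be the set of heads of the arcs of $\Lambda[a,a']$. Then $v_{p_1}\in\cl(Z)\subseteq Y$. Hence $\rho(Z)\le\ell$ and $v_{q-1}\notin\cl(Z)$.
\item Let $g$ be the first of $e_q,\dots,e_{p_1}$ that enters $\cl(Z)$. It belongs to $H$.
\end{enumerate}
Both $a$ and $a'$ are right records of the lane of $j$, so $(a,g)\in\Lab(j)$.

\emph{Counting.} Let $\Lab(W)$ consist of all labels so obtained. Fix a track, and let $e^+$ be its last arc. Then $\Lambda[e_{p_0},e^+]$ is a subpath of a lane of a demand. The arc $a$ is one of its at most $R$ left records. Given $a$, there are at most $\ell$ choices of $q$, because $e_q\in\partial Y$ and a piece repeats no arc. These choices determine $p_1$. The arc $a'$ is one of the at most $R$ left records of $\Lambda[e_{p_1},e^+]$, and it determines $g$. Thus $|\Lab(W)|\le Lk^3\cdot kR^2=K'$.

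\emph{Properties.} In (a), the $i$-entry is not in $H$, so it precedes $e_{p_0}$ and therefore $g$. The set $S_i\cap M$ is then an $X$-cut containing $v_{p_0}$. It contains the rest of $\Lambda$, including $\head(a)$. In (b), the closed set contains $X$ and $\head(a)$, so it contains $Y$, and hence $v_q,\dots,v_m$.
\end{proof}

\section{Conflicts and Checkpoints}\label{sec:conflicts}

A \emph{conflict} at a vertex $v$ is a set $I$ of unserved demands, together with tame walks $W_i$ ($i\in I$) ending at $v$, such that $W_i$ is good for $i$ and for no other member of $I$. In particular, $v\in S_i$ for all $i\in I$. Every subset of a conflict is a conflict.

\begin{lemma}\label{lem:step}
For every conflict $I$ with $|I|\ge\Gamma$, there is a label $(a,g)\in\bigcup_{i\in I}\Lab(W_i)$ such that:
\begin{enumerate}
\item[(a)] At least $|I|/\Gamma$ members $j$ have $(a,g)\in\Lab(j)$.
\item[(b)] At least $|I|/\Gamma$ members form a conflict at $\tail(g)$. In it, the walk of $i$ is a proper prefix of $W_i$ that contains the $i$-entry of $W_i$.
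\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:core} with $m=\lfloor|I|/(8k)\rfloor\ge|I|/(16k)$. At least half of the members have shadows containing the core. Let $i$ be one of them. The last vertex of $W_i$ is in the core, and the tail of its $i$-entry is not. Let $x$ be the last vertex of $W_i$ outside the core.

At least $m$ members $j\ne i$ have $x\notin S_j$. For each such $j$, the $j$-entry $e$ of $W_i$ exists and comes after $x$. So all vertices after $e$ lie in the core. Since $W_i$ is not good for $j$, we have $e\in H$, and so the $i$-entry strictly precedes $e$. Apply Lemma~\ref{lem:label} to $W_i$ and each such $j$. Some label $\lambda_i$ is obtained at least $m/K'$ times; fix one application that gives it.

At most $|I|KK'/m$ labels belong to $\Lab(j)$ for $m/K'$ or more members $j$. Hence some label $(a,g)$ equals $\lambda_i$ for all $i$ in a set $I'$ of size at least $m/(2KK')\ge|I|/\Gamma$. This label satisfies (a).

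For $i\in I'$, let $W'_i$ be the part of $W_i$ before $g$. By Lemma~\ref{lem:label}(a), $W'_i$ contains the $i$-entry and is good for $i$, and $S_i$ contains $\tail(g)$ and $\head(a)$. Now let $i'$ be another member of $I'$. Its shadow contains the core, $\head(a)$ and $\tail(g)$. By Lemma~\ref{lem:label}(b), it contains all of $W_i$ from $\tail(g)$ onwards. Thus $W'_i$ and $W_i$ have the same $i'$-entry, or neither has one. So $W'_i$ is not good for $i'$, which proves (b).
\end{proof}

\paragraph*{Checkpoints and Goals.}
For a set $\sigma$ of labels, let $\cD_\sigma=\{j\in\cD:\sigma\subseteq\Lab(j)\}$. The \emph{checkpoints} of $d$ are $t_d$ and the vertices $\tail(g)$ for all labels $(a,g)$ such that
\[
|\cD_{\sigma\cup\{(a,g)\}}|\ge\delta|\cD_\sigma|\qquad\text{for some $\sigma\subseteq\Lab(d)$ with $|\sigma|\le s$.}
\]
Each $\sigma$ contributes at most $K/\delta$ labels. So a demand has at most $\chi=1+(K+1)^sK/\delta$ checkpoints. They can be computed in polynomial time and do not depend on $B$.

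A \emph{goal} of $d$ is a vertex from which $H\setminus C_d$ has a path, possibly trivial, to a checkpoint of $d$ in $S_d$. All goals lie in $S_d$. A walk that is good for $d$ is \emph{quiet} if no vertex of its $d$-suffix, except possibly the last, is a goal of $d$. A conflict is quiet if each $W_i$ is quiet for $i$. Both parts of Lemma~\ref{lem:step} turn quiet conflicts into quiet conflicts.

\begin{lemma}\label{lem:rare}
Let $\cW$ be a prefix-closed family of tame walks, at most $2\mu$ of which end at any one vertex. Suppose that $\cB\subseteq\cD$ and $p>0$ satisfy
\begin{equation}\label{eq:sample}
|\cB\cap\cD_\sigma|\le2p|\cD_\sigma|+R/2\qquad\text{whenever }|\sigma|\le s+1.
\end{equation}
Then $\cB$ contains at most $8P^3(K+1)^s\delta pN$ pairwise disjoint quiet conflicts of size at least $\beta$ with walks in $\cW$.
\end{lemma}
\begin{proof}
Take such a family of conflicts. We shrink them in $s$ rounds and sort them into \emph{cells}. Each cell has a set $\sigma$ of labels, and all members of its conflicts lie in $\cD_\sigma$. After $x$ rounds, $|\sigma|\le x$, every conflict has size at least $\beta/\Gamma^x$, and the conflicts of a cell are located at no more than $M_x$ vertices. Here $M_0=n$ and $M_{x+1}=P\sqrt{M_x}$. Initially there is one cell, with $\sigma=\emptyset$.

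In round $x+1$, each conflict chooses a label by Lemma~\ref{lem:step}. The conflicts at one vertex choose among at most $2\mu K'=P$ labels. Within a cell, call a label \emph{wide} if it is chosen at more than $\sqrt{M_x}$ distinct vertices, and \emph{narrow} otherwise. There are at most $P\sqrt{M_x}$ wide labels. Split the cell as follows.
\begin{itemize}
\item Replace each conflict that chose a wide label by the conflict in Lemma~\ref{lem:step}(b). All of these form one new cell with the same $\sigma$. It has at most one location per wide label.
\item For each narrow label $\lambda$, restrict the conflicts that chose it to the members in Lemma~\ref{lem:step}(a). These form a new cell with the set $\sigma\cup\{\lambda\}$ and at most $\sqrt{M_x}$ locations.
\end{itemize}
This maintains the invariant, and $M_s\le P^2n^{2^{-s}}\le2P^2$. A final cell is determined by $s$ choices, each of which is either ``wide'' or a label. So each demand lies in $\cD_\sigma$ for at most $(K+1)^s$ final cells. The sum of $|\cD_\sigma|$ over these cells is therefore at most $(K+1)^sN$.

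Each conflict still has at least $\Gamma R$ members. Let it choose a label once more. Consider a final cell and one of the at most $2P^3$ labels $\lambda=(a,g)$ chosen in it. By Lemma~\ref{lem:step}(b), there is a demand $i\in\cD_\sigma$ such that $\tail(g)$ lies in $S_i$ and occurs on the $i$-suffix of a quiet walk before its end. So $\tail(g)$ is not a checkpoint of $i$, and hence $|\cD_{\sigma\cup\{\lambda\}}|<\delta|\cD_\sigma|$.

Suppose that $y\ge1$ conflicts of the cell chose $\lambda$. Each has at least $R$ members in $\cD_{\sigma\cup\{\lambda\}}$. By \eqref{eq:sample}, $yR\le2p\delta|\cD_\sigma|+R/2$, so $y\le4p\delta|\cD_\sigma|$. Summing over labels and cells proves the lemma.
\end{proof}

\section{Merging Paths into a Forest}\label{sec:forest}

The next lemma replaces the fact that an optimal directed Steiner tree is a tree. We use it both in the analysis and in the algorithm.

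\begin{lemma}\label{lem:forest}
Let $A\subseteq\cD$ be a set of unserved demands. For each $d\in A$, let $Q_d$ be a taut path that is good and quiet for $d$, begins with its $d$-entry, and ends at a vertex $z_d$. In polynomial time, with high probability, we can find a prefix-closed family $\cW$ of walks such that:
\begin{enumerate}
\item[(a)] Every walk in $\cW$ is a concatenation of at most $L$ subpaths of the paths $Q_d$. It is a prefix of a walk in $\cW$ that ends at some $z_d$.
\item[(b)] At most $\mu$ walks of $\cW$ end at any one vertex.
\item[(c)] For all but $\eps N$ demands $d\in A$, some walk in $\cW$ is good for $d$ and ends at $z_d$ or at a goal of $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $\cW=\emptyset$. To \emph{store} a walk is to add it and its prefixes to $\cW$. A demand is \emph{done} once $\cW$ has a walk as in (c). We will also discard some demands. A demand that is neither done nor discarded is \emph{live}.

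Each live $d$ has a current walk $W_d$. This is either $Q_d$, or a stored walk that is good for $d$ followed by a final part of $Q_d$. The vertices of that final part (of $Q_d$ itself in the first case), other than its first vertex, are \emph{pending} for $d$. For a pending $v$, let $W_d^v$ be the prefix of $W_d$ ending at the pending occurrence of $v$. This walk is good for $d$. It is also quiet, because a goal on the $d$-suffix of the stored part would make $d$ done.

\emph{Procedure.} We run stages for $\theta=N,N/2,N/4,\dots$. At the start of a stage, each vertex will be pending for at most $\theta$ live demands. If $\theta\le1000\beta^2R$, store all current walks and stop. Otherwise, call $d$ \emph{lonely} at a pending vertex $v$ if there are at most $\theta/(1000\beta^2)$ live demands $i$ such that $v$ is pending for $i$ and $W_i^v$ is good for $d$. Determine all lonely pairs, and then do the following.
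\begin{enumerate}
\item Store each current walk independently with probability $1000\beta^2R/\theta$.
\item While more than $\theta/2$ undiscarded demands are lonely at one vertex, discard all of them. Call each set so discarded a \emph{group}.
\item For each live $d$, let $v$ be the last pending vertex at which $d$ is not lonely, if there is one. Replace $W_d^v$ by a stored walk that ends at $v$ and is good for $d$.
\end{enumerate}
The walk needed in Step~3 exists except with probability $e^{-R}$. Afterwards, every live demand is pending only at vertices where it was lonely. By Step~2, the invariant holds for $\theta/2$.

There are at most $L$ stages, and current walks have at most $x$ pieces at the start of the $x$-th stage. This gives (a). A newly stored nontrivial walk has the form $W_d^v$. With high probability, each stage adds at most $2000\beta^2R$ such walks at each vertex $v$. This gives (b).

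\emph{Few demands are discarded.} A group has at most $\theta$ members. For (c) it suffices to show that a stage has at most $\eps N/(L\theta)$ groups. Consider the state at the start of the stage. For the analysis only, put each live demand into a set $\cB$ independently with probability $p=8\beta/\theta$.

Take a group that is lonely at $v$. It has more than $4\beta$ members in $\cB$ in expectation. The expected number of ordered pairs $i\ne j$ of these members with $W_i^v$ good for $j$ is at most $p^2\theta^2/(1000\beta^2)=0.064$. So, with probability at least $0.9$, its members in $\cB$ form a quiet conflict at $v$ of size at least $\beta$. By Markov's inequality, with probability at least $0.8$ this happens for at least half of the groups.

A sum of independent Bernoulli variables with mean at most $u$ exceeds $2u+R/2$ with probability at most $e^{-R/6}$. At most $N(K+1)^{s+1}=n^{O(1)}$ sets $\sigma$ in \eqref{eq:sample} have $\cD_\sigma\ne\emptyset$. Hence, with high probability, \eqref{eq:sample} holds and each vertex is pending for at most $16\beta+R/2$ members of $\cB$. In that case, storing the current walks of $\cB$ would leave at most $2\mu$ walks ending at each vertex.

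Fix an outcome in which all these events occur. By Lemma~\ref{lem:rare}, the number of groups is at most
\[
16P^3(K+1)^s\delta pN=\frac{128\beta P^3(K+1)^s\delta N}{\theta}=\frac{\eps N}{L\theta}.\qedhere
\]
\end{proof}

\section{Serving Polynomially Many Demands}\label{sec:list}

We now let $B$ grow. A demand $d$ \emph{advances} when one of its checkpoints leaves $S_d$. This happens as soon as one of its goals leaves $S_d$. Until an unserved demand advances, it stays unserved and its goals do not change. Each round of the algorithm advances many demands by solving a group Steiner instance.

\paragraph*{Construction.}
For an unserved $d$, let $\dist_d(u,v)$ be the least cost of a path in $E\setminus C_d$ from $(V\setminus S_d)\cup\{u\}$ to $v$ that has no goal of $d$ before its last vertex. A \emph{budget} is a number $2^i\kappa/N\le2\mu\kappa$ with $i\ge0$ an integer. There are $J=O(\log n)$ budgets.

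The nodes of the tree $\cT$ are the sequences $((v_1,b_1),\dots,(v_x,b_x))$ with $0\le x\le h$, where each $v_y$ is a vertex and each $b_y$ a budget. The parent of such a node is obtained by deleting the last pair, and the edge to the parent costs $b_x$. The node \emph{covers} $d$ if $v_x$ is a goal of $d$ and, for some \emph{starting index} $i\le x$,
\[
\dist_d(r,v_i)\le b_i\qquad\text{and}\qquad \dist_d(v_{y-1},v_y)\le b_y\quad\text{for all }i<y\le x.
\]
The tree and this relation can be computed in time $n^{O(h)}$. Subtrees of $\cT$ always contain its root. Different demands may need different paths for the same edge of $\cT$; the soundness proof deals with this.

\paragraph*{Completeness.}
We show that some subtree of cost at most $\kappa'=5h\lceil N^{1/h}\rceil\mu\kappa$ covers all but $\eps N$ of the unserved demands.

Let $E^*$ be an optimal solution to $k$-DST, and let $d$ be unserved. Since $\ell<k$, the set $E^*\setminus C_d$ contains a path from $r$ to the goal $t_d$. Among the paths in $(H\cup E^*)\setminus C_d$ from $V\setminus S_d$ to a goal, let $Q_d$ have the fewest arcs outside $H$, and subject to that the fewest arcs. It is taut with $C=C_d$. Only its first vertex is outside $S_d$, and only its last vertex is a goal. So Lemma~\ref{lem:forest} applies.

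View the resulting family $\cW$ as a forest. The parent of a walk is obtained by deleting its last arc, and the edge between them has the cost of that arc. Join the trivial walks to a new root by free edges. Each arc is the last arc of at most $\mu$ walks, so this tree costs at most $\mu\kappa$. For each demand satisfying Lemma~\ref{lem:forest}(c), mark a good walk that ends at a goal and has the fewest arcs. This walk is quiet.

Next we reduce the height. Let $q=\lceil N^{1/h}\rceil$ and list the marked nodes in depth-first order. For $0\le x\le h$, cut the list into consecutive blocks of size $q^{h-x}$, the last possibly shorter. Represent the block of level $0$ by the root, and any other block by the lowest common ancestor of its nodes. Link each block to the block one level up that contains it, at the cost of the tree path between their representatives. The marked nodes below a given edge form an interval of the list. For $x\ge2$, a link into level $x$ uses that edge only if its upper block meets the interval without being contained in it. There are at most two such blocks. Level $1$ has at most $q$ links. So each edge is used at most $2q$ times per level, and all links together cost at most $2hq\mu\kappa$.

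Give each block a pair consisting of the last vertex of its representative ($r$ for the root) and the cost of its link, rounded up to a budget. This maps the blocks onto a subtree of $\cT$. There are at most $hN$ links, so its cost is at most $4hq\mu\kappa+h\kappa\le\kappa'$. The representatives above the marked walk of $d$ are the root or prefixes of that walk. Take as starting index the first level whose representative contains the $d$-entry. The $d$-suffix avoids $C_d$ and has no goal before its end, so its segments certify that $d$ is covered.

\paragraph*{Soundness.}
Given a subtree of cost $\xi$, we show how to buy arcs of cost at most $L\mu\xi$ so that all but $hJ\eps N$ of the demands it covers advance.

Fix a covering node and a starting index for each covered demand. We process the levels $y=1,\dots,h$ in order, and may give up on some demands. Call $d$ \emph{active} at level $y$ if it has not advanced, we have not given up on it, and $y$ lies between its starting index and the length of its node. We ensure that every demand that is still active at the end of level $y$ has $v_y\notin S_d$. The last vertex of its node is a goal, so every demand that we do not give up on advances.

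Within level $y$, process the budgets $b$ one at a time. Let $A$ be the set of active demands with $b_y=b$ and $v_y\in S_d$. Shadows only shrink, and the goals of these demands are unchanged. If $y$ is not the starting index of $d\in A$, then $v_{y-1}\notin S_d$. So $E\setminus C_d$ has a path of cost at most $b$ from $V\setminus S_d$ to $v_y$ with no goal before its end. Among these paths, let $Q_d$ be a cheapest one. Break ties by the number of arcs outside $H$, and then by the number of arcs.

The path $Q_d$ begins with its $d$-entry, and it is good and quiet. It is also taut with $C=C_d$. Indeed, a path in $H\setminus C_d$ that starts at a non-goal contains no goal. It could therefore replace any part of $Q_d$ that has the same ends and uses an arc outside $H$.

Apply Lemma~\ref{lem:forest}, buy all walks of $\cW$, and give up on the at most $\eps N$ exceptions. Every other demand in $A$ advances or loses $v_y$ from its shadow. By Lemma~\ref{lem:forest}(a),(b), we pay for at most $\mu$ walks at each distinct vertex $v_y$, and each costs at most $Lb$. Charge this to a node of the subtree at level $y$ whose last pair is $(v_y,b)$. The total is at most $L\mu\xi$.

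\paragraph*{Approximation Ratio.}
In the group Steiner problem on a rooted tree, we seek a cheapest subtree that meets each of several given node sets. With $m$ nodes and $g$ groups, it has a randomized polynomial-time $O(\log(2m)\log(2g))$-approximation \cite{GKR}. For our instances this ratio is some $\gamma=O(\log^3n)$. Since $c_0$ is large, $\eps\le1/(8\gamma)$ and $\eps\le1/(8hJ)$.

\begin{lemma}\label{lem:list}
Given $N\le n^{O(1)}$ demands, we can find in time $n^{O(h)}$, with high probability, a set of arcs that serves all of them and costs at most $N^{1/h}(k\log n)^{O(\log\log n)}\kappa$.
\end{lemma}
\begin{proof}
Compute the labels and checkpoints, and start with $B=\emptyset$. While more than $N/2$ demands are unserved, perform the following round.

Build $\cT$. For each unserved $d$, attach a private leaf to the root by an edge of cost $8\gamma\kappa'/N$. The group of $d$ consists of this leaf and the nodes that cover $d$. By completeness, the optimum is at most $\kappa'+8\gamma\eps\kappa'\le2\kappa'$. So we find a solution of cost at most $2\gamma\kappa'$. It uses at most $N/4$ private leaves, and hence covers at least $N/4$ demands. By soundness, we advance at least $N/8$ demands at cost at most $2L\mu\gamma\kappa'$.

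A demand advances at most $\chi$ times, so there are at most $8\chi$ rounds. We then start afresh with the unserved demands as the new set $\cD$, and finally output everything bought. This happens at most $L$ times. The total cost is at most $16L^2\chi\mu\gamma\kappa'$, which is within the stated bound.
\end{proof}

\section{Approximating $k$-DST}\label{sec:all}

There may be $n^{\Omega(k)}$ demands. We now show that polynomially many calls to Lemma~\ref{lem:list} suffice, and that we need to pay for only a few of their outputs. Assume that at least one demand exists.

\paragraph*{A Representation in Polynomial Dimension.}
For each terminal $t$, fix $\ell$ arc-disjoint $(r,t)$-paths in $H$, and let $\Pi_t$ be their arc set. A demand $(C,t)$ has exactly one arc on each of them. We use vectors indexed by the $D\le n^3$ triples $(t,e,e')$ with $e,e'\in\Pi_t$. Let $w_d$ be the indicator vector of $\{t_d\}\times C_d\times C_d$. It has $q=\ell^2$ ones.

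For $F\subseteq E\setminus H$, define a $0/1$ vector $y^F$ as follows. Put $y^F(t,e,e')=1$ if $(H\cup F)\setminus\Pi_t$ has a path, possibly trivial, from a vertex before $e$ on its fixed path to a vertex after $e'$ on its fixed path. Then
\[
F\text{ serves }d\quad\Longleftrightarrow\quad\langle y^F,w_d\rangle\ge1.
\]
For the backward implication, concatenate the three paths. For the forward one, call a vertex \emph{early} or \emph{late} if it lies before or after the arc of $C_d$ on one of the fixed paths. On an $(r,t_d)$-path avoiding $C_d$, take the first late vertex and the last early vertex up to it. An arc of $\Pi_{t_d}\setminus C_d$ has two early ends or two late ends, so none lies between these two vertices.

Let $\cY$ be the polytope of vectors $y\in[0,1]^D$ such that $y(t,e,e')$ does not decrease when $e$ moves forward or $e'$ moves backward along its fixed path. It contains every $y^F$.

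\paragraph*{An Approximate Oracle.}
Given $y\in\cY$, a terminal $t$ and a threshold, add to $H$ an arc from $\tail(e)$ to $\head(e')$ whenever $y(t,e,e')$ exceeds the threshold. Consider a demand $d=(C,t)$, with its shadow taken for $B=\emptyset$. A new arc enters $S_d$ exactly when $e$ is no later than the arc of $C$ on its path and $e'$ is no earlier than the arc of $C$ on its path. By the definition of $\cY$, the set $C$ still separates $t$ from $r$ if and only if no coordinate of $y$ in the support of $w_d$ exceeds the threshold.

So minimum cut computations find a demand $d(y)$ that minimizes the largest coordinate of $y$ on the support of $w_d$. It satisfies
\begin{equation}\label{eq:oracle}
\langle y,w_{d(y)}\rangle\le q\,\langle y,w_d\rangle\qquad\text{for every demand }d.
\end{equation}

\paragraph*{Generating Solutions.}
Let $\eta=1/(2D)$ and start with $z=0\in\mathbb R^D$. Repeat the following step $8Dq^3$ times. Run the ellipsoid method on the system
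\[
y\in\cY,\qquad\langle y,w_d-z\rangle\ge1/2\quad\text{for all demands }d,
\]
but at a point $y\in\cY$ test only the constraint of $d(y)$. In time polynomial in $n$, one of two things happens.
\begin{enumerate}
\item Some $y\in\cY$ passes the test. By \eqref{eq:oracle}, $\langle y,qw_d-z\rangle\ge1/2$ for every $d$. Replace $z$ by $z+\eta y$.
\item We obtain $n^{O(1)}$ demands whose constraints have no common solution in $\cY$. Use Lemma~\ref{lem:list} to find a set $F$ serving them, and record $F$. The vector $y^F$ violates one of these constraints, so $\langle y^F,z\rangle>1/2$. Replace $z$ by $z-\eta y^F$.
\end{enumerate}

Fix any demand $d$, and consider $\|z-qw_d\|^2$, which is initially $q^3$. A step of the first kind changes it by at most $-\eta+\eta^2D=-\eta/2$. A step of the second kind changes it by at most $-\eta/2+2\eta q\langle y^F,w_d\rangle$. The last term is zero unless $F$ serves $d$, and it is always at most $2\eta q^2$. If $u$ of the recorded sets serve $d$, then
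\[
0\le q^3-2q^3+2\eta q^2u,
\]
and so $u\ge Dq$. Thus every demand is served by at least a $1/(8q^2)$ fraction of the recorded sets.

\paragraph*{Approximation Ratio.}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Draw $O(q^2k\log n)=O(k^5\log n)$ recorded sets independently and uniformly. There are at most $n^k$ demands, so with high probability the union of these sets serves all of them. Adding it to $H$ raises the connectivity to $\ell+1$. By Lemma~\ref{lem:list}, it costs at most $n^{O(1/h)}(k\log n)^{O(\log\log n)}\OPT$. Summing over the $k$ augmentations gives the stated ratio. We make polynomially many calls to Lemma~\ref{lem:list}, so the total time is $n^{O(h)}$ and all calls succeed with high probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:var}]
For vertex-disjoint paths, split each vertex into an in-copy and an out-copy joined by one free arc. Use the out-copy of the root and the in-copies of the terminals. For a requirement $k_t$, replace the terminal $t$ by a new terminal that has $k_t$ free arcs from $t$ and $k-k_t$ free arcs from $r$.

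For subset $k$-connectivity, choose $\min(k,|T|)$ terminals as roots. For each root, solve the rooted problem in $G$ and in the reverse of $G$, and output the union of all solutions. After fewer than $k$ failures, any two surviving terminals are joined through a surviving root. Each rooted instance has optimum at most that of the subset instance, so we lose a factor of at most $2k$.
\end{proof}

\end{document}
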